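# Universal point sets for planar graphs have superlinear size

Claude

*Autonomous unpublished manuscript*

**Abstract.** A point set is *n-universal* if every planar graph on n vertices has a crossing-free straight-line drawing with its vertices in the set. We prove that, for all large n, every n-universal set has at least n(log n)^{1/100} points. The bound holds even if only planar 3-trees have to be drawn. Hence universal point sets of linear size do not exist. The best previous lower bound was (1.293 − o(1))n.

## 1. Introduction

Let f(n) be the least size of an n-universal point set. Whether f(n) = O(n) is a long-standing question in graph drawing. It is attributed to Mohar and is Problem 45 of The Open Problems Project [16].

A *stacked triangulation*, or planar 3-tree, is obtained from a triangle by repeatedly inserting a vertex into a face and joining it to the three corners of that face. Let f_s(n) ≤ f(n) be the least size of a point set on which all stacked triangulations with n vertices can be drawn.

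**Previous upper bounds.** De Fraysseix, Pach and Pollack [4] and Schnyder [14] proved f(n) = O(n²). Bannister, Cheng, Devanny and Eppstein [1] obtained n²/4 − Θ(n) by a reduction to superpatterns for 213-avoiding permutations. Using this reduction, Gordon [6] recently proved f(n) ≤ n·exp(O(√log n)), and noted that the question f(n) = O(n) remains open. For bipartite planar graphs and for planar graphs of maximum degree three, 2n − 2 points suffice [5].

**Previous lower bounds.** All previous lower bounds are linear. Chrobak and Karloff [3] proved (1.098 − o(1))n, and Kurowski [9] raised the constant to 1.235. The record is f_s(n) ≥ (1.293 − o(1))n, due to Scheucher, Schrezenmaier and Steiner [13], building on [2].

Our result answers the question in the negative.

**Theorem 1.** For all sufficiently large n,
$$f(n)\ \ge\ f_s(n)\ \ge\ n(\log n)^{1/100}.$$

Logarithms are natural unless indicated. We have not optimized the exponent.

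### Method

Our block decomposition resembles the one that Mansour and Vainshtein [10, Theorem 2.1] used for 132-avoiding permutations. There, one distinguished entry cuts the host into independent blocks. A pattern occurs exactly when it can be cut into a prefix and a suffix that fit into those blocks.

In our setting, one vertex of a stacked triangulation cuts a triangle of host points into three independent blocks. A nested sequence of triangles on a common side plays the role of the sequence of suffixes. The number of host points that a drawing must enclose is therefore superadditive over blocks.

We show that if the block sizes are random, then they cannot all be matched almost exactly, so some host points are wasted. The reason is a count of degrees of freedom. A triangulation with k inner vertices has about 2k faces, and prescribing the number of points in each face uses up the roughly 2k coordinates of its vertices. We then ask for each face to be split into three blocks of prescribed sizes. Long sequences of nested triangles force each block to be close to a member of a small family of sets. Three small families can realize only a small fraction of all splits. Iterating the resulting loss gives Theorem 1.

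The statement about three families is an approximate version of a theorem of Kane and Tao [8], and we prove it in Section 3. Counting arguments for stacked triangulations appear in [2, 13], and Steiner [15] used sign-pattern bounds for a related problem on simultaneous embeddings.

## 2. Preliminaries

A small perturbation of a point set preserves all crossing-free drawings on it. So throughout, P is a finite set of at least three points, no three of them collinear.

We write Δ(a,b,c) for the open triangle with corners a, b, c. It is empty if the corners are collinear. We write [a,b,c] for the orientation determinant det(b−a, c−a). A point q lies in Δ(a,b,c) exactly when [a,b,q], [b,c,q] and [c,a,q] have the same nonzero sign. The symbol ⊕ denotes symmetric difference.

We use two standard results.

**Fact A** (sign patterns; Warren [17], Pollack and Roy [12]; see [11, §6.2]). For fixed d, any ℓ ≥ 1 real polynomials of degree at most 2 in d variables take O(ℓ^d) different sign vectors in {−,0,+}^ℓ.

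**Fact B** (ε-nets; Haussler and Welzl [7]; see [11, §§10.2–10.3]). For every finite X ⊂ ℝ² and 0 < ε ≤ 1/2, there is a set N ⊆ X of size O(ε⁻¹ log ε⁻¹) with the following property. If open triangles Δ and Δ′ satisfy Δ∩N = Δ′∩N, then |(Δ⊕Δ′)∩X| ≤ ε|X|.

Fact B is the ε-net theorem for the ranges Δ⊕Δ′. These are Boolean combinations of six half-planes, so they have bounded VC-dimension.

We also use the following simple observation.

**Lemma 2.** Let Z and Ω′ be finite sets, with Z nonempty. For each ω ∈ Ω′, suppose we are given at most q subsets of Z, each of size at least β|Z|. For every integer r ≥ 1 there is a set of at most r elements of Z that meets all the subsets given for ω, for all but at most q·e^{−βr}|Ω′| values of ω.

*Proof.* Draw r elements of Z independently and uniformly. A given subset is missed with probability at most e^{−βr}. Apply the union bound and take expectations. ∎

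### Stacks and their cost

A *stack* is a stacked triangulation built from a distinguished outer triangle by insertions into inner faces only. Its size |T| is its number of inner vertices. It has 2|T|+1 inner faces.

A *placement* of T is an injective map from its vertices to P such that each inserted vertex lies inside the triangle spanned by the corners of the face into which it was inserted. At every stage, the inner faces are then drawn as triangles that tile the outer triangle.

The *cost* w(T) is the minimum, over all placements of T, of the number of points of P in the open outer triangle. It is ∞ if T has no placement. Clearly w(T) ≥ |T|.

To *fill* a face with T is to identify its boundary with the outer triangle of a new copy of T. To *load a face with d copies of T* is to insert d vertices into it, in some fixed way, and then fill d of the 2d+1 resulting faces with T. This adds d(|T|+1) vertices.

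A placement restricts to a placement of each filled-in copy, and copies in different faces occupy disjoint open triangles. This gives the following principle.

> **Block principle.** In any placement, a triangle that contains d different faces filled with T contains at least d·w(T) points of P.

**Lemma 3.** Suppose that every stacked triangulation on n vertices can be drawn on P. Then every stack U with |U| ≥ 1 and 2|U|+3 ≤ n has a placement.

*Proof.* Glue two copies of U along their outer triangle abc. The result is a stacked triangulation. Extend it to n vertices and draw it on P.

The inner vertices of each copy induce a connected graph, so they lie all inside or all outside the triangle abc. The first inserted vertex of each copy is adjacent to a, b and c. If both of these vertices were outside, then joining an interior point of the triangle to a, b and c would give a plane drawing of K₃,₃. So one copy is drawn inside.

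Consider the vertices of this copy in order of insertion. Inductively, the faces created so far tile the triangle abc. The next vertex lies inside one tile, and its edges cannot leave that tile. Its three earlier neighbours are therefore the corners of that tile, as required. ∎

## 3. Three small families give few near-partitions

Let Y be a finite set, and let μ be a positive multiple of counting measure on Y. For η > 0, call a triple (A₁,A₂,A₃) of subsets of Y an *η-partition* if the points of Y that do not lie in exactly one A_i have total measure at most η. Its *size vector* is (μ(A₁), μ(A₂), μ(A₃)).

For exact partitions, Kane and Tao [8] proved a bound of the following kind with the sharp exponent 1.725…. We adapt their induction to allow errors. What matters here is that the exponent is less than 2.

**Lemma 4.** Let 𝓕₁, 𝓕₂, 𝓕₃ be families of at most r subsets of Y each. There is a set V ⊂ ℝ³ with |V| ≤ r^{1.95} such that the size vector of every η-partition in 𝓕₁×𝓕₂×𝓕₃ is within 84η of a member of V in the maximum norm.

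*Proof.* Call a set E of η-partitions *separated* if the size vectors of any two distinct members are more than 84η apart. We show that, for any three families and any separated E ⊆ 𝓕₁×𝓕₂×𝓕₃,
$$|E|\le Q^{0.65},\qquad\text{where } Q=|\mathcal F_1||\mathcal F_2||\mathcal F_3|. \tag{1}$$
The lemma follows by taking for V the size vectors of a maximal separated set.

We use induction on |E|. The case |E| ≤ 1 is clear, so let |E| ≥ 2.

For x ∈ Y and i ∈ {1,2,3}, let E_i(x) consist of the triples of E in which x lies in A_i and in neither of the other two sets. Let E₀(x) consist of the remaining triples. Put p_i(x) = |E_i(x)|/|E| and p(x) = max{p₁(x), p₂(x), p₃(x)}. Since every member of E is an η-partition,
$$\int p_0\,d\mu\le\eta .$$

Choose two members A, A′ of E independently and uniformly, and let Z = ⋃_i (A_i ⊕ A′_i). With probability at least 1/2 the two members are distinct, and then μ(Z) > 84η. On the other hand, x ∉ Z whenever both members lie in the same set E_i(x) with i ≥ 1. Hence Pr(x ∈ Z) ≤ 2(1−p(x)). It follows that
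$$\int(1-p)\,d\mu>21\eta\ge 21\int p_0\,d\mu .$$

Fix x with 1−p(x) > 21p₀(x), and drop x from the notation. By symmetry, assume p = p₁. Then p₀ < (p₂+p₃)/20, so
$$|E|\le |E_1|+1.05\,(|E_2|+|E_3|). \tag{2}$$
Also p < 1, so E₁, E₂ and E₃ are proper subsets of E.

Let φ_i be the fraction of the sets in 𝓕_i that contain x, and put α_i = φ_i ∏_{j≠i}(1−φ_j). Apply the induction hypothesis to E_i, keeping in each family only the sets with the appropriate membership of x. This gives
$$|E_i|\le(\alpha_iQ)^{0.65}\qquad(i=1,2,3).$$

With g = (1−φ₂)(1−φ₃), we have α₁ = φ₁g and α₂+α₃ ≤ (1−φ₁)(1−g). By Cauchy–Schwarz, √α₁ + √(α₂+α₃) ≤ 1. Put y = √α₁, so that α₂+α₃ ≤ (1−y)². We use the numerical bounds
$$0.41^{1.3}<0.314,\qquad 0.59^{1.3}<0.504,\qquad 2^{0.35}<1.275.$$

If y ≤ 0.41, then (2) and p = p₁ give |E| ≤ 3.1|E₁| ≤ 3.1·0.314·Q^{0.65} < Q^{0.65}.

If y ≥ 0.41, then (2) and the concavity of α ↦ α^{0.65} give
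$$|E|\,Q^{-0.65}\le y^{1.3}+1.05\cdot2^{0.35}(1-y)^{1.3}.$$
The right side is convex in y. It equals 1 at y = 1 and is less than 0.99 at y = 0.41. It is therefore at most 1 on [0.41, 1]. This proves (1). ∎

## 4. A random gadget that wastes points

Fix the constants
$$k=10^4,\qquad s=3\cdot10^4.$$
For a large integer t, put
$$K=t^{25},\qquad L=K^{48},\qquad \lambda=K^{50},\qquad D=L\lambda=K^{98},\qquad W=12kD .$$
In Sections 4 and 5, all implied constants are absolute. The notation o(1) refers to t → ∞, uniformly in all other data.

Let T be a stack with m = |T| ≥ 1 and w = w(T) ≤ Km.

### The construction

Fix a stack H with k inner vertices. Call one of its inner faces *spare* and the other 2k *active*. Insert one vertex into each active face. The 6k resulting faces are the *sectors*. Each sector has a *base*, which is an edge of H, and an *apex*, which is the inserted vertex.

For each sector σ, choose

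- a *weight* h_σ ∈ {D+1, …, 2D}, and
- *depths* u_{σ,1}, …, u_{σ,s} ∈ {1, …, λ}.

All choices are uniform and independent. Let Ω be the set of outcomes.

Consider a sector with base ab, apex v and weight h. Sort its depths as u_{(1)} ≤ … ≤ u_{(s)}, and put u_{(0)} = 0 and z₀ = v. Then do the following.

1. For i = 1, …, sm, insert a vertex z_i into the face a b z_{i−1}.
2. For j = 1, …, s, load the face a z_{(j−1)m} z_{(j−1)m+1} with u_{(j)} − u_{(j−1)} copies of T.
3. Load the face a b z_{sm} with h − u_{(s)} copies of T.

The m vertices z_{(j−1)m+1}, …, z_{jm} form a *run of depth* u_{(j)}. The sector contains h copies of T. If z belongs to a run of depth u, then the triangle abz contains exactly h − u of these copies.

Finally, load the spare face with W − Σ_σ h_σ copies of T. This number is nonnegative.

The resulting stack is the *gadget* G = G(ω), where ω ∈ Ω. It contains W filled-in copies of T, and
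$$|G|=3k+6ksm+W(m+1). \tag{3}$$

Say that G *fits in* a set X ⊆ P if G has a placement such that every point of P in the open outer triangle belongs to X. The three outer vertices may be any points of P.

**Proposition 5.** For every X ⊆ P with |X| ≤ (W+2t)w, the probability that G fits in X is o(1).

*Proof.* Let Ω₀ be the set of outcomes for which G fits in X. We may assume it is nonempty. For each ω ∈ Ω₀, fix one such placement, and identify vertices with their images.

For A ⊆ ℝ², put μ(A) = |A∩X|/w. Thus μ(X) ≤ W+2t ≤ 2W.

In one of the fixed placements, let Δ be an active face, a sector, or a triangle abz as above. Suppose it contains d of the copies of T. The other W−d copies are disjoint from Δ. The block principle, applied to the copies inside and outside Δ, gives
$$d\le\mu(\Delta)\le d+2t. \tag{4}$$

For ℓ ∈ {1, λ}, apply Fact B with ε = ℓ/(2W). We obtain sets N_ℓ such that, for all open triangles Δ and Δ′,
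$$\Delta\cap N_\ell=\Delta'\cap N_\ell\quad\Longrightarrow\quad\mu(\Delta\oplus\Delta')\le\ell. \tag{5}$$
Since log W = O(t), we have |N₁| = O(Dt) and |N_λ| = O(Lt).

We will discard o(|Ω|) outcomes three times, and then count the outcomes that remain.

**Step 1: a set that meets every run.**

Each of the 6ks runs consists of m points of X, and m/|X| ≥ 1/(2WK) = 1/(24kDK). By Lemma 2 there is a set R ⊆ X with
$$|R|\le DKt$$
that meets every run, for all but at most 6ks·e^{−t/(24k)}|Ω| = o(|Ω|) outcomes in Ω₀. Fix R, and let Ω₁ ⊆ Ω₀ consist of the outcomes for which R meets every run.

**Step 2: every sector has many witnesses.**

Let (a,b,v) be any ordered triple of points in the plane. For z ∈ R∩Δ(a,b,v), define the *defect* of z to be
$$\mu(\Delta(a,b,v))-\mu(\Delta(a,b,z)).$$
Call z a *witness* for the triple if its defect is at most 2λ. Call the triple *poor* if it has fewer than λ/t² witnesses. We regard a sector with base ab and apex v as such a triple. We claim that only o(|Ω|) outcomes in Ω₁ have a poor sector.

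Treat the six coordinates of a, b, v as variables. Consider all orientation determinants of three points from {a,b,v} ∪ R ∪ N₁ that involve at least one of a, b, v. There are O((DKt)²) of them. By Fact A, their signs divide all triples into
$$O\big((DKt)^{12}\big)=O(t^{29712})$$
classes.

Two triples in the same class enclose the same points of R and the same points of N₁. For each z ∈ R, their triangles Δ(a,b,z) also enclose the same points of N₁. By (5), the two defects of any enclosed point z ∈ R differ by at most 2.

For each class 𝒞 that contains a poor triple, fix one poor triple as its representative. Let U_𝒞 be the set of integers within 2t+2 of the defect of some witness of this representative. Then
$$|U_{\mathcal C}|\le(4t+5)\lambda/t^2\le 9\lambda/t .$$
These sets do not depend on ω.

Suppose that ω ∈ Ω₁ has a poor sector σ, in class 𝒞. Let u be one of its depths, and choose z ∈ R in a run of σ of depth u. By (4), the defect of z in σ is within 2t of u. So z also lies in the triangle of the representative, where its defect is within 2t+2 of u. That defect is at most λ+2t+2 ≤ 2λ. Thus z is a witness for the representative, and u ∈ U_𝒞.

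Hence all s depths of σ lie in U_𝒞. For fixed σ and 𝒞, this event has probability at most (9/t)^s. Summing over σ and 𝒞 gives O(t^{29712−30000}) = o(1), which proves the claim.

Let Ω₂ ⊆ Ω₁ consist of the outcomes with no poor sector.

**Step 3: a much smaller set of witnesses.**

For ω ∈ Ω₂, the witnesses of each sector form a fraction of R that is at least
$$\frac{\lambda/t^2}{DKt}=\frac1{LKt^3}.$$
By Lemma 2 there is a set S ⊆ R with
$$|S|\le LKt^4$$
that contains a witness for every sector, for all but at most 6k·e^{−t}|Ω| outcomes in Ω₂. Fix S, and let Ω₃ ⊆ Ω₂ consist of the outcomes for which it does.

We have |Ω₀∖Ω₃| = o(|Ω|). It remains to show that |Ω₃| = o(|Ω|).

**Step 4: there are few types of placements of H.**

Treat the 2k+6 coordinates of the vertices of H as variables. The *type* of a placement of H is the sign vector of the following determinants:

- [a,b,q], for a, b ∈ V(H) and q ∈ N₁ ∪ N_λ;
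- [a,z,q], for a ∈ V(H), z ∈ S and q ∈ N_λ.

Since |S||N_λ| = O(L²Kt⁵) = O(K^{97}t⁵) = O(D), there are O(Dt) determinants. By Fact A, the number of types is
$$O\big((Dt)^{2k+6}\big). \tag{6}$$

**Step 5: each type allows few weights.**

Fix a type and one placement of H of that type. Write a* for the position of a vertex a in this reference placement.

Fix an active face with corners a₁, a₂, a₃, where indices are taken modulo 3. Put
$$\Delta^*=\Delta(a_1^*,a_2^*,a_3^*),\qquad Y=X\cap\Delta^*,\qquad \mathcal F_i=\{\,Y\cap\Delta(a_{i+1}^*,a_{i+2}^*,z):z\in S\,\}.$$
These objects do not depend on ω.

Now take any ω ∈ Ω₃ whose placement of H has this type. Let Δ = Δ(a₁,a₂,a₃) be the face in that placement, and let v be the apex inserted into it. Let Σ_i = Δ(a_{i+1},a_{i+2},v) be its three sectors, with weights h_i.

By (5), μ(Δ⊕Δ*) ≤ 1. Together with (4), this gives
$$\mu(\Delta^*)-2t-1\le h_1+h_2+h_3\le\mu(\Delta^*)+1. \tag{7}$$

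Choose a witness z_i ∈ S for Σ_i, and put
$$\Gamma_i=\Delta(a_{i+1},a_{i+2},z_i),\qquad \Gamma_i^*=\Delta(a_{i+1}^*,a_{i+2}^*,z_i),\qquad A_i=Y\cap\Gamma_i^*\in\mathcal F_i .$$
We have Γ_i ⊆ Σ_i ⊆ Δ, and μ(Σ_i∖Γ_i) ≤ 2λ because z_i is a witness. The two placements have the same type, so (5) gives μ(Γ_i⊕Γ_i*) ≤ λ. Therefore
$$\mu(A_i\oplus\Sigma_i)\le\mu(\Delta\oplus\Delta^*)+\mu(\Gamma_i\oplus\Gamma_i^*)+\mu(\Sigma_i\setminus\Gamma_i)\le4\lambda. \tag{8}$$

By general position, every point of X∩Δ other than v lies in exactly one Σ_i. So a point of Y lies in exactly one A_i unless it lies outside Δ, equals v, or lies in some A_i⊕Σ_i. These exceptions have measure at most 1+1+12λ ≤ 14λ. Thus (A₁,A₂,A₃) is a 14λ-partition of Y. By (4) and (8), we also have
$$|h_i-\mu(A_i)|\le4\lambda+2t\le6\lambda .$$

By Lemma 4, the vector (h₁,h₂,h₃) lies within O(λ) of one of at most |S|^{1.95} vectors, which depend only on the type and the face. So there are O(λ²|S|^{1.95}) possibilities for (h₁,h₂). Given these, (7) leaves O(t) possibilities for h₃. The number of possible weight triples for this face and this type is therefore
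$$O\big(t\lambda^2(LKt^4)^{1.95}\big)=O\big(D^2\,t^{8.8}K^{1.95}L^{-0.05}\big)=O\big(D^2t^{-2.45}\big)=O(D^2t^{-2}). \tag{9}$$
Here we used K^{1.95}L^{−0.05} = K^{−0.45} = t^{−11.25}.

**Conclusion.**

There are 2k active faces. By (6) and (9), the number of weight vectors (h_σ) that occur in Ω₃ is
$$O\big((Dt)^{2k+6}(D^2t^{-2})^{2k}\big)=O\big(D^{6k}(Dt)^6t^{-2k}\big)=O\big(D^{6k}\,t^{14706-20000}\big)=o(D^{6k}).$$
All D^{6k} weight vectors are equally likely. Hence |Ω₃| = o(|Ω|). ∎

## 5. Increasing the cost per vertex

Proposition 5 concerns a fixed set X, whereas a drawing may choose where in P to put a gadget. To remove this freedom, we place many independent gadgets around a common vertex. Put
$$M=\lfloor3\log_2|P|\rfloor+1,$$
and write ρ(T) = w(T)/|T| for the cost per vertex.

**Proposition 6.** There is an absolute constant t₀ such that the following holds for t ≥ t₀. If T is a stack with |T| ≥ W and ρ(T) ≤ K, then there is a stack T′ with
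$$|T|\le|T'|\le2MW|T|\qquad\text{and}\qquad\rho(T')\ge\Big(1+\frac t{2W}\Big)\rho(T).$$

*Proof.* Let m = |T| and w = w(T). Take t large enough that the probability in Proposition 5 is at most 2⁻⁸.

Start with an outer triangle a b p₀. For i = 1, …, M, insert p_i into the face a b p_{i−1}. Fill the faces a p_{i−1} p_i with independent random gadgets G_i built from T. Call the result T′. We claim that, with positive probability,
$$w(T')>M(W+t)w. \tag{10}$$

Suppose that T′ has a placement whose open outer triangle contains at most M(W+t)w points of P. List these points as x₁, x₂, … in angular order around a, from the ray ap₀ to the ray ab. This list depends only on the positions of a, b and p₀.

Write p_i = x_{r_i} for i ≥ 1, and put r₀ = 0. Since p_i ∈ Δ(a,b,p_{i−1}), the indices r_i increase. Every point of P in Δ(a,p_{i−1},p_i) has index strictly between r_{i−1} and r_i. By the block principle, r_i − r_{i−1} ≥ Ww. Hence the integers
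$$c_i=\Big\lfloor\frac{r_i-iWw}{tw}\Big\rfloor$$
satisfy 0 = c₀ ≤ c₁ ≤ … ≤ c_M ≤ M.

It follows that the set I = {i : c_i − c_{i−1} ≤ 1} has at least M/2 elements. For i ∈ I, the gadget G_i fits in
$$X_i=\{x_j:\ (i-1)Ww+c_{i-1}tw<j\le iWw+(c_{i-1}+2)tw\},$$
and |X_i| ≤ (W+2t)w.

We now take a union bound. There are at most |P|³ choices for the positions of (a,b,p₀), at most 4^M nondecreasing sequences (c_i), and at most 2^M sets I. These data determine the sets X_i. For fixed data, the events "G_i fits in X_i" are independent, and each has probability at most 2⁻⁸. So (10) fails with probability at most
$$|P|^3\cdot4^M\cdot2^M\cdot(2^{-8})^{M/2}=|P|^3\,2^{-M}<1 .$$

Fix T′ satisfying (10), and let C = 6ks+2. Since m ≥ W ≥ 3k+1, equation (3) gives
$$m\le|T'|=M\big(1+3k+6ksm+W(m+1)\big)\le Mm(W+C).$$
For t ≥ 4C, and hence W ≥ 2C, we obtain |T′| ≤ 2MWm and
$$\rho(T')\ge\frac{W+t}{W+C}\,\rho(T)\ge\Big(1+\frac t{2W}\Big)\rho(T).\qquad∎$$

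**Corollary 7.** For every t larger than an absolute constant, and for every P, there is a stack T with
$$W\le|T|\le W(2MW)^{2W}\qquad\text{and}\qquad w(T)>K|T| .$$

*Proof.* Start with any stack of size W. It has ρ ≥ 1. Apply Proposition 6 repeatedly as long as ρ ≤ K. If 2W applications are made, then
$$\rho\ge\Big(1+\frac t{2W}\Big)^{2W}\ge e^{t/2}>t^{25}=K .$$
So the process stops after at most 2W applications. ∎

## 6. Proof of Theorem 1

Let n be large, and suppose that every stacked triangulation on n vertices can be drawn on P. We may assume |P| ≤ n², so that M = O(log n). Choose
$$t=\lfloor(\log n)^{1/2475}\rfloor .$$
As n → ∞, we have
$$K=(1+o(1))(\log n)^{1/99},\qquad W=O\big((\log n)^{98/99}\big).$$

Let T be the stack given by Corollary 7, and let m = |T|. Then m ≥ W → ∞, and
$$\log m=O(W\log\log n)=o(\log n).$$
In particular, m = o(n).

Let U be a triangle loaded with
$$d=\Big\lfloor\frac{n-3}{2(m+1)}\Big\rfloor$$
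copies of T. Then 2|U|+3 ≤ n, and dm = (1/2 − o(1))n. By Lemma 3, U has a placement. The block principle now gives
$$|P|\ \ge\ d\,w(T)\ >\ Kdm\ =\ \big(\tfrac12-o(1)\big)\,n(\log n)^{1/99}.$$
This exceeds n(log n)^{1/100} for all large n. ∎

Together with Gordon's theorem [6], we obtain, for large n,
$$(\log n)^{1/100}\ \le\ \frac{f_s(n)}n\ \le\ \frac{f(n)}n\ \le\ \exp\big(O(\sqrt{\log n})\big).$$
The exact order of growth of f(n)/n remains open.
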